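\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

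\title[The universal multi-partitioned index]{The universal multi-partitioned index and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete Riemannian spin manifold of dimension $n$. The
multi-partitioned indices of Schick and Zadeh are all images of one class, the
push-forward of the Dirac class to the K-homology of the nerve of a cover of $M$.

Our main result is that this class itself vanishes if $\scal\ge\sigma>0$ and every
ball of radius $Cn/\sqrt\sigma$ lies in a member of the cover. The constant $C$ is
universal and the order in $n$ is optimal. The result is integral, allows
$C^*$-algebra coefficients, has a local form, and needs no bounded geometry. In
particular, uniformly positive scalar curvature forces the Dirac class to vanish in
coarse K-homology, although the coarse Novikov conjecture, which predicts this, is
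false.

As an application, the multi-partitioned obstruction to positive scalar curvature
extends from Euclidean targets to all uniformly contractible manifolds.

The proof deforms the metric along a path on which a partition of unity becomes
flat, and turns this path into a null-homotopy of Kasparov modules.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected complete Riemannian spin manifold of dimension $n\ge2$.
If $M$ is partitioned by $q$ coarsely transversal hypersurfaces with compact
transverse intersection $N$, the signed distances form a proper map
$f\colon M\to\R^q$. This map is \emph{uniformly expansive}: the diameter of $f(B)$
is bounded in terms of the diameter of $B$. Schick and Zadeh \cite{SZ} push Roe's
coarse index forward along $f$ and prove that the result is the index of the Dirac
operator of $N$. They deduce that the scalar curvature is not uniformly positive on
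any quadrant if $\hat A(N)\ne0$.

This argument depends on the fact that the Roe algebra of $\R^q$ detects the whole
K-homology of $\R^q$. For general spaces the corresponding statement is false
\cite{DFW}, even rationally and with bounded geometry \cite{OAInov}. We show that
the obstruction holds in K-homology itself, so that the Roe algebra is not needed.

Throughout, $A$ is a unital real $C^*$-algebra and $E\to M$ is a bundle of finitely
generated projective Hilbert $A$-modules with metric connection. The twisted Dirac
operator has a class $[D_E]\in KO_n(M;A)$ in locally finite K-homology. Everything
below holds in complex K-theory too, with the same proofs.

\begin{definition}
A \emph{cover} of $M$ is a locally finite family $\cU=(U_i)$ of relatively compact
open sets with union $M$. It has \emph{radius} $R$ if every closed ball of radius
$R$ lies in some $U_i$. A subordinate partition of unity defines a proper map
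$\Phi\colon M\to|\cU|$ to the nerve, unique up to proper homotopy. The
\emph{universal multi-partitioned index} is
\[
  \ind_\cU(D_E):=\Phi_*[D_E]\in KO_n(|\cU|;A).
\]
\end{definition}

For a $q$-manifold $X$ with a chart centred at $x_0$, let $\beta\in KO^q_c(X)$ be
the Bott class of the chart, and let $\kappa\colon KO_n(X;A)\to KO_{n-q}(A)$ be the
pairing with $\beta$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $\cU$ be a cover of the complete spin manifold $M$.
\begin{enumerate}
\item Let $F\colon|\cU|\to X$ be a proper continuous map to a $q$-manifold. Let
$f\colon M\to X$ be properly homotopic to $F\circ\Phi$ and smooth near
$N:=f^{-1}(x_0)$, with $x_0$ a regular value. Then
\[
  \kappa(F_*\ind_\cU(D_E))=\ind(D_{N,E|_N})\in KO_{n-q}(A).
\]
\item Let $E$ be flat, let $\sigma>0$, and assume that $\cU$ has radius
\[
  R=10^{10}\,n/\sqrt\sigma .
\]
Let $\cU'$ consist of the members of $\cU$ which contain a point with
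$\scal<\sigma$. Then $\ind_\cU(D_E)$ lies in the image of
$KO_n(|\cU'|;A)\to KO_n(|\cU|;A)$. In particular,
\[
  \scal\ge\sigma\quad\Longrightarrow\quad\ind_\cU(D_E)=0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that the members of $\cU$ have uniformly bounded diameter. Then every
continuous proper uniformly expansive $f\colon M\to\R^q$ is properly homotopic to
some $F\circ\Phi$, with $F$ affine on simplices. In this case (1) is the
K-homology form of the index theorem of \cite{SZ}. Its extension to other targets is
formal, and the new assertion is (2). We have not tried to make the numerical
constant small. The order $n/\sqrt\sigma$ cannot be improved, by Example
\ref{ex:sphere}.
\end{remark}

The coarse K-homology of $M$ is the direct limit of the groups $KO_*(|\cU|;A)$ over
uniformly bounded covers of increasing radius \cite{HRcbc}. So we obtain:

\begin{corollary}\label{cor:coarse}
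If $M$ is a complete spin manifold of uniformly positive scalar curvature and $E$
is flat, then $[D_E]$ vanishes in the coarse K-homology of $M$.
\end{corollary}

The partitioned manifold index theorem for one hypersurface is due to Roe, see
\cite{Roe,Higson}. Several hypersurfaces are treated by Siegel \cite{Siegel} and in
\cite{SZ}, and the theorem was extended to higher indices by Zeidler
\cite{Zeidler1,Zeidler2}. Noncompact submanifolds are allowed in \cite{BL,HdK,EW}.
Engel and Wulff \cite{EW} obtain an obstruction from a submanifold of any
codimension, provided that its Thom class lies in the image of a coarse co-assembly
map. For Euclidean targets there is also the quantitative cube inequality of Gromov
and Wang--Xie--Yu \cite{WXY}.

Corollary \ref{cor:coarse} was known whenever the coarse assembly map is injective,
for instance under the hypotheses of Yu's theorem \cite{Yu}. Ma, Wang, Xie, Yu and
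Zhu \cite{MWXYZ} recently proved that the equivariant Dirac class of a closed spin
manifold of positive scalar curvature vanishes in
$KO^\Gamma_n(\underline E\Gamma)$. This gives the untwisted corollary for universal
covers with the lifted metric. For arbitrary complete manifolds, the Urysohn width
theorem of OpenAI \cite{OAIwidth} controls the fundamental class at a scale
depending on $n$. It does not concern the components of $\hat A(M)\cap[M]$ of lower
degree, or torsion classes.

The geometric input for Theorem \ref{thm:main} is the following deformation. A
\emph{weighted metric} is a pair $(g,\lambda)$ of a metric and a smooth function
$\lambda\ge0$. Its weighted scalar curvature, as used by Perelman, is
\[
  S(g,\lambda)=\scal_g+2\Delta\lambda-|d\lambda|^2,\qquad\Delta=\dv\nabla .
\]

\begin{proposition}\label{prop:flat}
Put $m=3\cdot10^9\,n$ and let $\sigma>0$. Let $(U_i)$ be a cover of $(M,g)$, and let
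$v_i\in C_c^\infty(U_i)$ satisfy $v_i\ge0$ and $|dv_i|\le1$. Then there are smooth
paths of weighted metrics $(g_s,\lambda_s)$ and of functions $v_{i,s}\ge0$, for
$s\in[0,\infty)$, which start at $(g,0)$ and $v_i$ and satisfy
\begin{enumerate}
\item $g_s\ge g$ and $S(g_s,\lambda_s)\ge\scal_g-\sigma$;
\item $\supp v_{i,s}\subset\supp v_i$ and $v_{i,s}\ge v_i-m/\sqrt\sigma$;
\item $|dv_{i,s}|_{g_s}\le2^{2-s}$.
\end{enumerate}
\end{proposition}

The method behind this proposition is not ours. Deformation by graphs goes back to
Schoen and Yau \cite{SY}. Treating one function at a time, and paying for the loss
of curvature by a telescoping trace, is due to OpenAI \cite{OAIiness}. In
\cite{OAIwidth,OAIspec} the loss is made independent of the number of functions, by
a reserve that is quadratic in the weight and an equation that depends on the
weight. There the steps also have compact support. Deformations of this kind were
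first combined with Dirac operators in \cite{MWXYZ}.

We follow this strategy and add two things. An explicit equation makes the scale
linear in $n$. Moreover, we realize the deformation by a path along which the
curvature bound persists. The path yields a null-homotopy of the K-homology class,
which on a noncompact space is stronger than the vanishing of all its index
pairings. We give full proofs and use no result of those papers.

Theorem \ref{thm:main} implies the following obstruction. A metric space is
\emph{uniformly contractible} if for each $r$ there is $r'$ such that every
$r$-ball is contractible in the concentric $r'$-ball. It has \emph{bounded
geometry} if it has a subset which is $c$-dense for some $c$ and, for each $r$,
meets the $r$-balls in a bounded number of points.

\begin{theorem}\label{thm:obstruction}
Let $X$ be a uniformly contractible complete Riemannian manifold of dimension
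$q\ge1$. Let $f\colon M\to X$ be continuous, proper and uniformly expansive, and
smooth near $N:=f^{-1}(x_0)$, with $x_0$ a regular value. Let $E$ be flat. Assume
that
\begin{itemize}
\item $\ind(D_{N,E|_N})$ has infinite order, for example $E$ is the trivial line
bundle and $\hat A(N)\ne0$; or
\item $\ind(D_{N,E|_N})\ne0$ and $X$ has bounded geometry.
\end{itemize}
Then for every $\sigma>0$ there is $\rho$ such that $f(\{\scal<\sigma\})$ is
$\rho$-dense in $X$.
\end{theorem}

A quadrant of $\R^q$ contains arbitrarily large balls outside every compact set. So
the case $X=\R^q$ contains the obstruction of \cite{SZ}.

\section{Basics of K-homology and weighted scalar curvature}

For a second countable locally compact space $Z$ we put
\[
  KO_n(Z;A)=KKO(C_0(Z),A\hat\otimes Cl_n),
\]
see \cite{Kasparov,HR}. These groups are homotopy functors for proper maps, and
classes can be restricted to open subsets. For closed $Z'\subset Z$ the sequence
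\begin{equation}\label{eq:exact}
  KO_n(Z';A)\to KO_n(Z;A)\to KO_n(Z\setminus Z';A)
\end{equation}
is exact.

We use the following standard analytic facts, see \cite{HPS,Ebert}. Let $g_s$ be a
smooth family of metrics over a compact interval $I$, all larger than one complete
metric. The $Cl_n$-linear Dirac operators twisted by $E$ form an odd regular
self-adjoint operator $D$ on the Hilbert $C(I,A)\hat\otimes Cl_n$-module of families
of $L^2$-spinors. The smooth compactly supported sections are a core. Let $\chi$ be
a \emph{normalizing function}, that is, a continuous odd function with limits $\pm1$
at $\pm\infty$. Then $[\chi(D),a]$ and $a(1-\chi(D)^2)$ are compact for
$a\in C_c^\infty(M\times I)$.

For a single metric, $\chi(D)$ represents $[D_E]$. This class is independent of the
metric and the connection, restricts to the Dirac class on open subsets, and is
multiplicative for products; compare \cite[Chapters 10 and 11]{HR}. These
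properties give the well-known topological form of the partitioned index theorem.

\begin{lemma}\label{lem:formula}
Let $f\colon M\to X$ be a proper continuous map to a $q$-manifold which is smooth
near $N=f^{-1}(x_0)$, with $x_0$ a regular value. Then
\[
  \kappa(f_*[D_E])=\langle[D_E],f^*\beta\rangle=\ind(D_{N,E|_N}).
\]
\end{lemma}

\begin{proof}
Over a small coordinate ball $B\cong\R^q$ around $x_0$, the map $f$ is a proper
submersion, hence isomorphic to the projection $N\times B\to B$. The class $\beta$
comes from $B$, so the pairing can be computed on $N\times B$. There $[D_E]$ is the
product $[D_{N,E|_N}]\times[D_B]$, and $\langle[D_B],\beta\rangle=1$.
\end{proof}

The next lemma says that $\chi(D)$ is almost degenerate on flat functions supported
where $S$ is positive. It is a variant of the estimate behind Roe's partial
vanishing theorem \cite{RoePartial}.

\begin{lemma}\label{lem:operator}
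For each $\sigma>0$ there are a normalizing function $\chi$ and a constant $c$ with
the following property. Let $E$ be flat, and let $(g,\lambda)$ be a complete
weighted metric with $S(g,\lambda)\ge\sigma$ on an open set $G$. Then for
$a\in C_c^\infty(G)$
\[
  \|[\chi(D),a]\|+\|a(1-\chi(D)^2)\|\le c\sup|da| .
\]
\end{lemma}

\begin{proof}
Put $\nabla'\xi=\nabla\xi+\frac12d\lambda\otimes\xi$. For compactly supported $\xi$,
the Lichnerowicz formula and an integration by parts give the identity of
$C^*$-valued inner products
\[
  \langle D\xi,D\xi\rangle
  =\langle\nabla'\xi,\nabla'\xi\rangle+\tfrac14\langle S\xi,\xi\rangle .
\]
Hence $\|Da\xi\|\ge2e\|a\xi\|$ for $\xi$ in the domain of $D$, where
$e=\sqrt\sigma/4$.

Choose $\chi\colon\R\to[-1,1]$ smooth, odd and equal to $1$ on $[e,\infty)$, and put
$\psi=1-\chi^2$. Then $D\psi(D)=\psi(D)\psi_1(D)$ for a continuous function $\psi_1$
bounded by $e$. Therefore
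\[
  2e\|a\psi(D)\|\le\|Da\psi(D)\|\le\sup|da|+e\|a\psi(D)\| ,
\]
which bounds the second term. After complexification we have
$\|[\exp(iyD),a]\|\le|y|\sup|da|$. As the Fourier transform of $\chi'$ is
integrable, this bounds the first term.
\end{proof}

We now describe the elementary deformation of a weighted metric. Write
$\dv_\lambda Y=\dv Y-Y(\lambda)$ for the divergence with respect to
$e^{-\lambda}d\mathrm{vol}_g$.

\begin{definition}
For a vector field $w$ with $|w|<1$ define $(g^w,\lambda^w)$ by
\begin{equation}\label{eq:stretch}
  (g^w)^{-1}=g^{-1}-w\otimes w,\qquad
  \lambda^w=\lambda-\tfrac12\log(1-|w|^2),
\end{equation}
and put $S^w=S(g^w,\lambda^w)$. Then $g^w\ge g$ and $\lambda^w\ge\lambda$, and the
measure $e^{-\lambda}d\mathrm{vol}_g$ is unchanged.

A smooth odd function $t\colon\R\to(-1,1)$ is \emph{admissible} if $t'>0$ and
$p\,t(p)\,t'(p)\le2(1-t(p)^2)$. Given such a $t$ and a smooth function $u$, we write
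\[
  p=|du|,\qquad\nu=\nabla u/p,\qquad w=t(p)\,\nu,\qquad k=\dv_\lambda w .
\]
The field $w$ is smooth also where $p=0$. Where $p>0$, we denote by $\Sigma$ the
level sets of $u$, by $\II$ their second fundamental form, and by $H=\dv\nu$ their
mean curvature. We abbreviate $t(p)$ by $t$.
\end{definition}

With $\ell=1/p$ we have the standard identities
\begin{equation}\label{eq:level}
\begin{gathered}
  k=\nu(t)+tH-t\,\nu(\lambda),\qquad\nabla_\nu\nu=-\nabla^\Sigma\log\ell,\\
  \nu(H)=-\ell^{-1}\Delta_\Sigma\ell-\Ric(\nu,\nu)-|\II|^2 .
\end{gathered}
\end{equation}
The following comparison is the one of \cite{OAIwidth,OAIspec}.

\begin{lemma}\label{lem:comparison}
For admissible $t$ and $\theta\in[0,1]$ we have $S^{\theta w}-S\ge\theta^2\cQ$ on
$\{p>0\}$, where
\[
  \cQ=2w(k)+k^2+\nu(t)^2+\frac{t^2H^2}{n-1}.
\]
\end{lemma}

\begin{proof}
For $\theta>0$ the function $\theta t$ is again admissible, so we may take
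$\theta=1$. Locally $g=\ell^2du^2+g_u$. The Gauss equation and \eqref{eq:level} give
\begin{align*}
  \scal_g&=\scal_\Sigma-2\ell^{-1}\Delta_\Sigma\ell-2\nu(H)-H^2-|\II|^2,\\
  \Delta\lambda&=\nu\nu(\lambda)+H\nu(\lambda)+\Delta_\Sigma\lambda
    +\langle\nabla^\Sigma\log\ell,\nabla^\Sigma\lambda\rangle .
\end{align*}
With $B(Y)=2Y(\dv_\lambda Y)+(\dv_\lambda Y)^2$, it follows that
\[
  S=S(g_u,\lambda-\log\ell)-|\nabla^\Sigma\log\ell|^2-|\II|^2-B(\nu).
\]
Put $c=\sqrt{1-t^2}$. The deformation replaces $\ell$, $\nu$ and $\II$ by $\ell/c$,
$c\nu$ and $c\,\II$. It fixes $g_u$, $\lambda-\log\ell$ and $\dv_\lambda$. It
multiplies $\nabla^\Sigma\log\ell$ by $1-ptt'/c^2\in[-1,1]$. Hence
\[
  S^w-S\ge t^2|\II|^2+B(\nu)-B(c\nu).
\]
For any function $a$ one has
\[
  B(a\nu)=a^2B(\nu)+2\nu(a^2)\dv_\lambda\nu+\nu\nu(a^2)-\nu(a)^2 .
\]
Since $c^2+t^2=1$, we get $B(\nu)-B(c\nu)=B(w)+\nu(t)^2+\nu(c)^2$. Finally,
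$|\II|^2\ge H^2/(n-1)$.
\end{proof}

\section{Flattening a family of functions}

In this section we prove Proposition \ref{prop:flat}. No spin structure is needed.
We fix
\[
  m=3\cdot10^9\,n,\qquad\eps=1/40,\qquad\mu=1+\lambda/m\ge1,
\]
and write $\mu^w=1+\lambda^w/m$. The main step treats a single function.

\begin{lemma}\label{lem:step}
Let $(g,\lambda)$ be a weighted metric on $M$ and let $\sigma,\Lambda,\gamma>0$. Let
$O\subset M$ be open, and let $v\in C^\infty_c(O)$ satisfy $v\ge0$ and
$|dv|\le\Lambda$. Then there are a vector field $w$ with compact support in $O$ and
$|w|<1$, and a smooth function $\tilde v\ge0$, such that
\[
  \supp\tilde v\subset\supp v,\qquad
  \tilde v\ge v-\frac{\Lambda m}{5\sqrt\sigma},\qquad
  |d\tilde v|_{g^w}\le\frac\Lambda2,
\]
and, for all $\theta\in[0,1]$,
\begin{equation}\label{eq:step}
  S^{\theta w}-\sigma(\mu^{\theta w})^2\ \ge\
  S-\sigma\mu^2-\frac{\sigma\mu^2}{4n\Lambda^2}\,w(v)^2-\gamma .
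\end{equation}
\end{lemma}

\begin{proof}
After rescaling $g$ and $v$ we may assume that $\Lambda=1$ and $\sigma=\eps^2m^2$.
We then need $\tilde v\ge v-8$. We may also assume that $M$ is closed. Indeed,
shrink $O$ to be relatively compact, and double a compact domain whose interior
contains $\overline O$. Extend $g$ and $\lambda\ge0$ from a neighbourhood of
$\overline O$, and extend $v$ by zero.

\smallskip\noindent\emph{Step 1: the equation.}
Fix a smooth function $\varrho$ with $\varrho=0$ on $(-\infty,0]$,
$0\le\varrho'\le1$ and $\varrho(y)\ge y-1$. Put $v_0=\varrho(v-4)$. For $|z|<1$ and
$\lambda\ge0$ define
\[
  h(z,\lambda)=m\Bigl(\frac{b(z)}{\mu}+\eps\mu z\Bigr),\qquad
  b(z)=\frac{z}{(1-z^2)^5}.
\]
Then $h$ is odd in $z$, satisfies $h_z\ge\eps m$, and tends to $\pm\infty$ as
$z\to\pm1$.

Choose a smooth function $\varphi$ on $[0,\infty)$ which vanishes on $[0,1/16]$ and
equals $\exp(-1/(y-1/16))$ for $y$ slightly larger than $1/16$. We require
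$0<\varphi'\le8$ on $(1/16,\infty)$ and $\varphi'=8$ on $[1/7,\infty)$. The value
$\varphi(1/9)$ can be as small as we like. Let $t_*$ be the smooth odd function
given for $p\ge0$ by
\[
  t_*(p)=\bigl(\varphi(p^2)/(1+\varphi(p^2))\bigr)^{1/2},
  \qquad\text{and put}\quad\eta=t_*(1/3)>0 .
\]
We fix $\varphi$ such that
\begin{equation}\label{eq:eta}
  25000\,m\,\eta^2\max\mu^2\le\gamma .
\end{equation}

Let $t_1$ be smooth, odd, compactly supported, nonnegative on $[0,\infty)$, and
equal to $p$ on $[0,1/3]$. Put $t=t_*+\delta t_1$ for a small $\delta>0$, and
$\tau=(t^2+\eta^2)^{1/2}$. From $7y\le1+\varphi(y)\le1+8y$ we get
\[
  \frac{pt_*t_*'}{1-t_*^2}\le\frac87,\qquad p^2(1-t_*^2)\le\frac17,\qquad
  (1-t_*^2)^{-1}\le1+8p^2 .
\]
So for all small $\delta$ the function $t$ is admissible, equals $\delta p$ on
$[0,1/4]$, and satisfies, for $p\ge0$,
\begin{equation}\label{eq:t}
\begin{gathered}
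  p^2(1-t^2)\le1/4,\qquad(1-t^2)^{-1/2}\le1+3p,\\
  \tau^2\le5\eta^2\ \text{ if }p\le1/3,\qquad\tau^2\le2t^2\ \text{ if }p\ge1/3 .
\end{gathered}
\end{equation}
We will solve
\begin{equation}\label{eq:pde}
  k=\tau\,h(u-v_0,\lambda),\qquad|u-v_0|<1,
\end{equation}
for $u$. As before, $p=|du|$, $w=t(p)\nu$ and $k=\dv_\lambda w$.

\smallskip\noindent\emph{Step 2: a solution satisfies \eqref{eq:step}.}
It suffices to work on $\{p>0\}$, since the inequality extends to the closure by
continuity and $w=0$ elsewhere. Put $a=\nu(t)+t^2h/\tau$. Using
$\nu(\tau)=t\nu(t)/\tau$ and $t\le\tau$, we find
\begin{align*}
  \cQ&=2t\tau\,\nu(h)+a^2+\Bigl(\tau^2-\frac{t^4}{\tau^2}\Bigr)h^2
     +\frac{t^2H^2}{n-1}\\
     &\ge2t\tau\,\nu(h)+\frac{(a+tH)^2}{n}.
\end{align*}
Here $\nu(h)=h_z\,(p-\nu(v_0))+h_\lambda\,\nu(\lambda)$. By \eqref{eq:level} and
\eqref{eq:pde},
\[
  t\,\nu(\lambda)=a+tH-(\tau+t^2/\tau)h .
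\]
Insert this and minimize over the value of $a+tH$. The result is
\[
  \cQ\ge2t\tau h_z\,(p-\nu(v_0))-2(\tau^2+t^2)hh_\lambda-n\tau^2h_\lambda^2 .
\]
We have $h_\lambda=\eps z-b/\mu^2$, and $b$ has the sign of $z$. Hence
\[
  -hh_\lambda=m\Bigl(\frac{b^2}{\mu^3}-\eps^2\mu z^2\Bigr),\qquad
  h_\lambda^2\le\frac{b^2}{\mu^3}+\eps^2\mu .
\]
As $n\le m$, this gives
\begin{equation}\label{eq:Q}
  \frac\cQ m\ge2t\tau\Bigl(\frac{b'}\mu+\eps\mu\Bigr)(p-\nu(v_0))
  +\tau^2\Bigl(\frac{b^2}{\mu^3}-5\eps^2\mu\Bigr).
\end{equation}

Next we bound the growth of $\mu^2$. With $y=-\frac12\log(1-\theta^2t^2)$, the
second inequality of \eqref{eq:t} yields
\[
  (\mu^{\theta w})^2-\mu^2\le\frac\mu m(2y+y^2)\le\frac{2\mu}m(e^y-e^{-y})
  \le\frac{2\mu}m\,\theta^2t^2(1+3p).
\]
Combining this with Lemma \ref{lem:comparison} and \eqref{eq:Q}, we obtain
\[
  S^{\theta w}-\sigma(\mu^{\theta w})^2-(S-\sigma\mu^2)\ge\theta^2m\,\cG,
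\]
where
\[
  \cG=2t\tau\Bigl(\frac{b'}\mu+\eps\mu\Bigr)(p-\nu(v_0))
  +\tau^2\Bigl(\frac{b^2}{\mu^3}-7\eps^2\mu\Bigr)-6\eps^2\mu\,t\tau p .
\]

We claim that
\begin{equation}\label{eq:b}
  2b'\le b^2/\mu^2+4900\,\mu^3 .
\end{equation}
Indeed, $b'\le10x^6$ with $x=(1-z^2)^{-1}$. If $x\le\frac52\sqrt\mu$, then
$20x^6\le4900\mu^3$. Otherwise $z^2\ge3/5$ and $x^4\ge39\mu^2$, so that
$b^2/\mu^2=z^2x^{10}/\mu^2\ge20x^6$.

Since $|\nu(v_0)|\le1$, inequality \eqref{eq:b} shows that
$\cG\ge-5000\,\tau^2\mu^2$ at every point. There are now three cases.
\begin{itemize}
\item If $p\le1/3$, then $m\cG\ge-\gamma$ by \eqref{eq:t} and \eqref{eq:eta}.
\item If $p\ge1/3$ and $|\nu(v_0)|\ge1/6$, then
$\tau^2\le2t^2\le72\,w(v_0)^2\le72\,w(v)^2$. So
$m\cG\ge-360000\,m\mu^2w(v)^2$, and $360000\,m\le\sigma/(4n)$ by the choice of $m$.
\item If $p\ge1/3$ and $|\nu(v_0)|\le1/6$, then $p-\nu(v_0)\ge p/2$, and
\[
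  \cG\ge\eps\mu\bigl((1-6\eps)t\tau p-7\eps\tau^2\bigr)
  \ge\eps\mu\tau^2\Bigl(\frac{1-6\eps}{3\sqrt2}-7\eps\Bigr)\ge0 .
\]
\end{itemize}
This proves \eqref{eq:step} for the field $w$ of any solution.

\smallskip\noindent\emph{Step 3: existence.}
From now on, constants may depend on all data except $\delta$. Define
\[
  \cL=t'\,\nabla^2_{\nu,\nu}+\frac tp\,\tr_{T\Sigma}\nabla^2,\qquad
  \omega=t+t'+|t''|+\frac{t'^2}{t}.
\]
The operator $\cL$ is elliptic, equals $\delta\Delta$ where $p\le1/4$, and satisfies
$\cL u=\dv w$. Let $\omega_*$ be formed from $t_*$ as $\omega$ is from $t$, with
$\omega_*=0$ on $[0,1/4]$. It is continuous and bounded, and
$\omega\le2\omega_*+C\delta$ for $p\ge1/10$.

Differentiate the first identity of \eqref{eq:level} along $\nu$ and use the other
two. This gives
\begin{align*}
  \nu(k)={}&\cL p+t''\nu(p)^2+\Bigl(t'-\frac tp\Bigr)\nu(p)H-t|\II|^2
     +\Bigl(\frac{t'}p-\frac{2t}{p^2}\Bigr)|\nabla^\Sigma p|^2\\
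  &-t'\nu(p)\nu(\lambda)-\frac tp\langle\nabla^\Sigma p,\nabla\lambda\rangle
     -t\,(\Ric+\nabla^2\lambda)(\nu,\nu).
\end{align*}
Absorbing the term with $H$ into $-t|\II|^2$, we get
\begin{equation}\label{eq:bochner}
  \nu(k)\le\cL p+C\,\omega(p)\,(1+|dp|^2)\qquad\text{where }p\ge1/10 .
\end{equation}

Let $k_0$ be the function $k$ belonging to $u=v_0$. It is bounded in $C^1$,
uniformly in $\delta$. For $\vartheta\in[0,1]$ consider the equation
\[
  k=\tau\,h(u-v_0,\lambda)+\vartheta k_0,\qquad|u-v_0|<1 .
\]
For $\vartheta=1$ it is solved by $v_0$. Its linearization is elliptic with zeroth
order coefficient $-\tau h_z<0$, hence invertible. So the set of $\vartheta$ for
which there is a solution is open.

At a maximum of $u-v_0$ we have $k\le k_0$, hence $h\le C/\eta$. Minima are treated
in the same way. Thus $|u-v_0|\le z_0$ for a constant $z_0<1$. At a maximum of $p$
with $p\ge1$, inequality \eqref{eq:bochner} gives $\nu(k)\le C$, while the equation
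gives $\nu(k)\ge\eta\eps m(p-1)-C$. Thus $p\le P$ for a constant $P$.

For fixed $\delta$ the equation is therefore uniformly elliptic along its solutions.
The H\"older estimate for the gradient \cite[Theorem 13.1]{GT} and the Schauder
estimates bound all derivatives of $u$. So the set of solvable $\vartheta$ is also
closed. Hence \eqref{eq:pde} has a smooth solution, and $p\le P$ with $P$
independent of $\delta$.

\smallskip\noindent\emph{Step 4: the solution is small outside $\supp v$.}
On $\{v\le4\}$ we have $v_0=0$ and $|u|<1$. A positive maximum of $u-v/4$ on this
set is therefore attained where $v<4$. At such a point $p\le1/4$, so that
\[
  \eta\eps m\,u\le k\le\tfrac\delta4\dv_\lambda\nabla v\le C\delta .
\]
The same argument applies to $-u$. Hence $|u|\le v/4+C\delta$ on $\{v\le4\}$. In
particular,
\begin{equation}\label{eq:small}
  |u|\le C\delta\qquad\text{on the closure of }G:=M\setminus\supp v .
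\end{equation}

Choose an open set $O_1$ with $\supp v\subset O_1$ and $\overline{O_1}\subset O$. We
claim that $p<1/4$ outside $O_1$ for small $\delta$. Let $\zeta\ge0$ be smooth, equal
to $P$ on $\supp v$, and zero outside $O_1$. For a number $K>0$ to be chosen,
consider a maximum point of
\[
  Z=p+Ku^2-\zeta
\]
on $\overline G$. If it lies in $\partial G$, or if $p<1/10$ there, then
$\max Z\le1/10+CK\delta^2$, and the claim follows.

Suppose instead that it lies in $G$ and that $p\ge1/10$ there. For $\delta$ small in
terms of $K$, we have at this point $|dp|\le|d\zeta|+1$ and
\[
  \cL p\le\cL\zeta-2Kt'p^2-2Ku\,\cL u .
\]
Here $|\cL\zeta|\le C\omega$, and $\cL u=k+w(\lambda)$ is bounded. By
\eqref{eq:small}, both $h$ and $h_\lambda$ are $O(\delta)$, so \eqref{eq:pde} gives
$\nu(k)\ge\eta\eps mp-C\delta$. Now \eqref{eq:bochner} yields
\begin{equation}\label{eq:contra}
  \eta\eps m\,p+2Kt_*'(p)\,p^2\le C_1\,\omega_*(p)+C_1(1+K)\delta,
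\end{equation}
with $C_1$ independent of $K$ and $\delta$. The continuous function $\omega_*$
vanishes wherever $t_*'$ does. So we can fix $K$ such that
\[
  C_1\omega_*\le\tfrac12\eta\eps mp+2Kt_*'p^2\qquad\text{on }[1/10,P].
\]
Then \eqref{eq:contra} is impossible for small $\delta$, which proves the claim.

On $M\setminus\overline{O_1}$ we now have $w=\delta\nabla u$, and \eqref{eq:pde}
reads
\[
  \Delta u-\langle d\lambda,du\rangle
  =\delta^{-1}(|w|^2+\eta^2)^{1/2}\,h(u,\lambda).
\]
We apply interior estimates on this open set. By \eqref{eq:small} the right side is
bounded, so $u$ is locally bounded in $C^{1,\alpha}$. Then the right side is
$O(1/\delta)$ in $C^{0,\alpha}$, so $w$ is locally bounded in $C^{1,\alpha}$. Then
the right side is $O(1/\delta)$ in $C^{1,\alpha}$, so $w$ is locally bounded in
$C^{2,\alpha}$. Since $|w|\le\delta/4$, it follows that $w\to0$ in
$C^2_{\mathrm{loc}}(M\setminus\overline{O_1})$ as $\delta\to0$.

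\smallskip\noindent\emph{Step 5: conclusion.}
Let $\psi\in C_c^\infty(O)$ take values in $[0,1]$ and equal $1$ near
$\overline{O_1}$. For small $\delta$ the field $\psi w$ satisfies \eqref{eq:step}.
On the closure of $\{\psi\ne1\}$ this follows from Step 4, and elsewhere from Step 2.

Put $\tilde v=\varrho(u-1)$. It vanishes where $v\le4$, and
$\tilde v\ge u-2\ge v_0-3\ge v-8$. On its support $\psi=1$, and
$|d\tilde v|^2_{g^w}\le p^2(1-t^2)\le1/4$. So $\psi w$ and $\tilde v$ have all the
required properties.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Number the members of the cover by $i=1,2,\dots$, and put $\sigma_j=2^{-j}\sigma$.
We construct the path on the intervals $[j,j+1]$ inductively, writing $S_s$ and
$\mu_s$ for the quantities belonging to $(g_s,\lambda_s)$. At time $j$ we will have
functions $v_i^j\ge0$, supported in $\supp v_i$, with $|dv_i^j|_{g_j}\le2^{-j}$. We
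start with $(g,0)$ and $v_i^0=v_i$.

For $i=1,2,\dots$ in turn, apply Lemma \ref{lem:step} to the current weighted metric
and to $v_i^j$. Use $O=U_i$, $\Lambda=2^{-j}$, $\gamma=2^{-i}\sigma_j/4$, and
$\sigma_j$ in place of $\sigma$. This is allowed because the metrics only increase.
We obtain a field $w_i$ and a function $v_i^{j+1}$. During the time interval
$[j+1-2^{1-i},j+1-2^{-i}]$ we deform by $\theta w_i$, where $\theta$ increases
smoothly from $0$ to $1$ and is constant near the ends. Each compact set meets only
finitely many $U_i$. So the path extends smoothly to $s=j+1$, and
$|dv_i^{j+1}|_{g_{j+1}}\le2^{-j-1}$.

By \eqref{eq:stretch}, $\sum_iw_i\otimes w_i=g_j^{-1}-g_{j+1}^{-1}$. Taking the trace
with respect to $g_j$ gives
\[
  \sum_i4^j\,w_i(v_i^j)^2\le\sum_ig_j(w_i,w_i)\le n .
\]
Now add the inequalities \eqref{eq:step}, and use that $\mu_s\ge1$ is nondecreasing
in $s$. For $s\in[j,j+1]$ we get
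\[
  S_s-\sigma_j\mu_s^2\ge S_j-\sigma_j\mu_j^2-\tfrac14\sigma_j\mu_s^2
  -\tfrac14\sigma_j ,
\]
and hence $S_s-\sigma_{j+1}\mu_s^2\ge S_j-\sigma_j\mu_j^2$. By induction,
$S_s\ge\scal_g-\sigma$ for all $s$. This proves (1).

Furthermore,
\[
  v_i^j\ge v_i-\frac m{5\sqrt\sigma}\sum_{l\ge0}2^{-l/2}\ge v_i-\frac m{\sqrt\sigma}.
\]
Put $v_{i,s}=v_i$ for $s\le1$. For $j\ge1$ and $s\in[j,j+1]$, let $v_{i,s}$ pass
smoothly from $v_i^{j-1}$ to $v_i^j$ through convex combinations, being constant near
the ends. Then (2) holds, and $|dv_{i,s}|_{g_s}\le2^{1-j}\le2^{2-s}$.
\end{proof}

\section{The universal index and obstructions to positive scalar curvature}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In (1) we have $F_*\ind_\cU(D_E)=f_*[D_E]$, so Lemma \ref{lem:formula} applies.

For (2), consider the functions
\[
  \tfrac34\bigl(\min\{d(\,\cdot\,,M\setminus U_i),R\}-R/6\bigr)_+ .
\]
Smoothing them, we find $v_i\in C_c^\infty(U_i)$ with $v_i\ge0$, $|dv_i|\le1$ and
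$\max_iv_i\ge R/2$ everywhere. Apply Proposition \ref{prop:flat} with $\sigma/2$ in
place of $\sigma$. Since $m\sqrt{2/\sigma}<0.45R$, we have $\sum_iv_{i,s}\ge R/20$.
So the functions
\[
  \phi_{i,s}=v_{i,s}\Big/\sum_lv_{l,s}
\]
form partitions of unity subordinate to $\cU$, and define maps
$\Phi_s\colon M\to|\cU|$. Each $U_i$ meets only finitely many $U_l$. Hence, for each
$i$,
\begin{equation}\label{eq:flat}
  \sup|d\phi_{i,s}|_{g_s}\to0\qquad(s\to\infty).
\end{equation}

Call $i$ \emph{good} if $U_i$ does not belong to $\cU'$, and let $G$ be the union of
the good $U_i$. Then $S(g_s,\lambda_s)\ge\sigma/2$ on $G$ for all $s$. The open set
$V=|\cU|\setminus|\cU'|$ consists of the points with at least one nonzero good
barycentric coordinate. By \eqref{eq:exact}, we have to show that $\ind_\cU(D_E)$
restricts to zero on $V$.

Let $\mathcal A$ be the algebra of those polynomials in the barycentric coordinates
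in which every monomial contains a good coordinate. By the Stone--Weierstrass
theorem it is dense in $C_0(V)$. For $a\in\mathcal A$, the functions
$a_s=a\circ\Phi_s$ are smooth and supported in a fixed compact subset of $G$. By
\eqref{eq:flat}, $\sup|da_s|_{g_s}\to0$.

Let $D_s$ be the twisted Dirac operator of the complete metric $g_s$, and let $\chi$
be the function of Lemma \ref{lem:operator} for $\sigma/2$. The continuous families
of $L^2$-spinors which vanish as $s\to\infty$ form a Hilbert module $\mathcal H$ over
\[
  \mathcal C=C_0([0,\infty),A)\hat\otimes Cl_n .
\]
The algebra $C_0(V)$ acts on $\mathcal H$ through the maps $\Phi_s$, and
$T=(\chi(D_s))_s$ is an odd self-adjoint operator on $\mathcal H$. For
$a\in\mathcal A$, the operators $[T,a]$ and $a(1-T^2)$ are compact over every compact
interval. By Lemma \ref{lem:operator}, their norms at $s$ tend to zero as
$s\to\infty$. So they are compact on $\mathcal H$, and by density this holds for all
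$a\in C_0(V)$.

Thus $(\mathcal H,T)$ defines an element of $KKO(C_0(V),\mathcal C)$. Its evaluation
at $s=0$ is the restriction of $\ind_\cU(D_E)$ to $V$. But $\mathcal C$ is
contractible, so this group is zero.
\end{proof}

We now turn to maps into uniformly contractible manifolds.

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Put $Y=f(\{\scal<\sigma\})$ and let $R$ be as in Theorem \ref{thm:main}. Choose $r$
such that $d(y,y')\le R$ implies $d(f(y),f(y'))\le r$. Let $\{x_i\}\subset X$ be a
locally finite $c$-dense set. If $X$ has bounded geometry, take one as in the
definition. Let $V_i$ be the open ball of radius $r_1=r+c+1$ around $x_i$. Let $Q$ be
the nerve of $(V_i)$, with nerve map $\Psi\colon X\to Q$, and let $Q'$ be the full
subcomplex on those $i$ for which $V_i$ meets $Y$.

The sets $f^{-1}(V_i)$ form a cover $\cU$ of radius $R$, with nerve map
$\Psi\circ f$. We have $|\cU|\subset Q$ and $|\cU'|\subset Q'$. Theorem
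\ref{thm:main} therefore gives
\begin{equation}\label{eq:pair}
  \langle[D_E],f^*\Psi^*\xi\rangle=0\qquad
  \text{for all }\xi\in KO_c^q(Q\setminus Q'),
\end{equation}
where $\xi$ is extended by zero to $Q$.

If $X$ has bounded geometry, then $Q$ is finite-dimensional, and we put $Q_0=Q$.
Otherwise let $Q_0$ be the $(q+1)$-skeleton of $Q$. Uniform contractibility and
induction over skeleta give a proper map $F\colon Q_0\to X$ which sends the vertex
$i$ to $x_i$, and all simplices to sets of diameter at most some $r_2$. By simplicial
approximation, $\Psi$ is homotopic to a map $\Psi_0\colon X\to Q_0$, with each point
moving inside a closed simplex. Then $F\Psi_0$ is at bounded distance from the
identity. By uniform contractibility and induction over the skeleta of a fine
triangulation of $X$, it is properly homotopic to the identity.

Suppose that some point of $X$ has distance more than $r_1+r_2$ from $Y$. A small
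ball around it misses $F(Q_0\cap Q')$. As $X$ is connected, $\beta$ comes from this
ball. So $F^*\beta$ comes from a class $\xi_0\in KO^q_c(Q_0\setminus Q')$, and
$\Psi_0^*\xi_0=\beta$. If $Q_0=Q$, then \eqref{eq:pair} and Lemma \ref{lem:formula}
show that $\ind(D_{N,E|_N})=0$.

In the other case we use the Pontryagin character, which is a natural isomorphism
\[
  KO_c^q(\,\cdot\,)\otimes\Q\cong\bigoplus_jH_c^{q+4j}(\,\cdot\,;\Q).
\]
The character of $\xi_0$ lies in degree $q$, because $\xi_0$ is pulled back from a
$q$-ball. Restriction to the $(q+1)$-skeleton is an isomorphism on $H^q_c$. Hence a
nonzero multiple of $\xi_0$ extends to $Q\setminus Q'$, and \eqref{eq:pair} shows
that $\ind(D_{N,E|_N})$ has finite order. In both cases we have contradicted the
hypothesis.
\end{proof}

For closed manifolds, the linear dependence on $n$ gives a bound for Gromov's
filling radius \cite{Gromov} that is independent of the dimension. Recall that $M$
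embeds isometrically in $L^\infty(M)$ by $x\mapsto d(x,\cdot)$.

\begin{corollary}
Let $M$ be a closed spin manifold with $\scal\ge n(n-1)$. Then $\hat A(M)\cap[M]$
vanishes in the rational homology of the $2\cdot10^{10}$-neighbourhood of $M$ in
$L^\infty(M)$. In particular, the rational filling radius of $M$ is at most
$2\cdot10^{10}$.
\end{corollary}

\begin{proof}
For $\sigma=n(n-1)$ we have $R+2<2\cdot10^{10}$. Cover $M$ by the open balls of
radius $R+2$ around the points of a finite $1$-dense set. Map the nerve to
$L^\infty(M)$ by sending vertices to centres and extending affinely. The image lies
in the $(R+2)$-neighbourhood of $M$, and there the composition with $\Phi$ is
linearly homotopic to the inclusion. By Theorem \ref{thm:main}, $\Phi_*[D]=0$. By the
Atiyah--Singer theorem, the homological character of $[D]$ is $\hat A(M)\cap[M]$.
\end{proof}

\section{Optimality of the scale and open questions}

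\begin{example}\label{ex:sphere}
The unit sphere $S^n$ has $\scal=\sigma=n(n-1)$. For every $R<\pi/2$ it has a cover
of radius $R$ by finitely many open hemispheres. Their nonempty intersections are
contractible, so $\Phi$ is a homotopy equivalence. Lemma \ref{lem:formula}, applied
to the identity, shows that $[D]\ne0$. Hence $\ind_\cU(D)\ne0$. So the radius in
Theorem \ref{thm:main} has to be at least $\frac\pi2\sqrt{n(n-1)/\sigma}$, and the
theorem is optimal up to a universal factor.
\end{example}

Three problems are not settled here.

\begin{question}
\begin{enumerate}
\item Is the round sphere extremal? That is, does $\scal\ge n(n-1)$ imply
$\ind_\cU(D)=0$ for every cover of radius larger than $\pi/2$?
\item Does Theorem \ref{thm:obstruction} hold for torsion indices if $X$ does not
have bounded geometry? The examples of \cite{DFW} show that, for such $X$, integral
K-theoretic information can be lost in passing to nerves.
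\item Is there an equivariant form of Theorem \ref{thm:main} for arbitrary proper
actions? For free cocompact actions, and without control of the scale, this is proved
in \cite{MWXYZ}. Our deformation depends on an ordering of the cover and is not
equivariant.
\end{enumerate}
\end{question}

\end{document}
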